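# Boundedness of trianguline representations and the Breuil–Mézard conjecture for GL₂ and GL₃

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Breuil–Mézard conjecture over every finite extension of $\mathbb Q_p$, for all regular Hodge types and all inertial types, in dimension two ($p\ge3$) and dimension three ($p\ge5$). We also prove the corresponding automorphy lifting theorems, whose only hypothesis at $p$ is that the representation be de Rham with distinct Hodge–Tate weights. In any dimension, we reduce both statements to potential diagonalizability in minimal weight. The main new ingredient is a uniform bound on the reductions modulo $p$ of the Galois representations in an affinoid family of $(\varphi,\Gamma)$-modules.

## 1. Introduction

Calegari, Emerton, Gee and Mavrides [CEGM] prove an explicit description of the set $W(\bar\rho)$ of Serre weights of a two-dimensional representation $\bar\rho$ of $G_K$, for $K/\mathbb Q_p$ unramified. Serre weights are expected to control much more than lifts of small weight. The Breuil–Mézard conjecture [BM, Ki2, EG1] predicts that they govern lifts of every regular weight and type. It is the local counterpart of automorphy lifting in arbitrary regular weight.

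### Results

Throughout, $p>2$ and $n\ge2$. The coefficient field $E/\mathbb Q_p$ is finite and is enlarged as needed. It has integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $1$.

Let $K/\mathbb Q_p$ be finite and let $\bar\rho:G_K\to \mathrm{GL}_n(\mathbb F)$ be continuous. A *type* $t=(\lambda,\tau,*)$ consists of a dominant weight $\lambda=(\lambda_{\kappa,i})$, where $\kappa$ runs over the embeddings $K\to E$, an inertial type $\tau$, and a symbol $*\in\{\mathrm{cr},\mathrm{ss}\}$. Let $R^t_{\bar\rho}$ be Kisin's framed deformation ring [Ki1] for potentially crystalline, respectively potentially semistable, lifts of inertial type $\tau$ and Hodge–Tate weights $\lambda_{\kappa,i}+1-i$.

Put $\sigma(t)=V_\lambda\otimes\sigma^*(\tau)$, a representation of $\mathrm{GL}_n(\mathcal O_K)$, where $V_\lambda$ is algebraic of highest weight $\lambda$. Among irreducible generic representations of $\mathrm{GL}_n(K)$, the representation $\sigma^{\rm ss}(\tau)$ occurs exactly in those of inertial type $\tau$, and $\sigma^{\rm cr}(\tau)$ exactly in those which also have $N=0$. The multiplicity is one in both cases [EG2, §8.2].

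Consider the following statement about minimal weight.

> **PD$(n,p)$.** Every $n$-dimensional potentially crystalline representation of a finite extension of $\mathbb Q_p$, with weights $0,-1,\dots,1-n$ at each embedding, is potentially diagonalizable in the sense of [BLGGT].

This is a theorem for $n=2$, $p\ge3$ (Gee–Kisin [GK], building on [Ki3]) and for $n=3$, $p\ge5$ (Bartlett–Le Hung–Levin [BLL, Theorem 1.1]). **In these cases Theorems A and B are therefore unconditional.**

**Theorem A.** *Assume PD$(n,p)$ and $p\nmid n$. For every $K$ and $\bar\rho$ there are unique integers $\mu_\sigma(\bar\rho)\ge0$, indexed by the Serre weights $\sigma$, such that for every type $t$*
$$e(R^t_{\bar\rho}/\varpi)=\sum_\sigma\,[\overline{\sigma(t)}:\sigma]\,\mu_\sigma(\bar\rho).$$

Here $e$ is the Hilbert–Samuel multiplicity. By [EG2, §8.3], the geometric conjecture on the Emerton–Gee stack follows.

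Over a CM field, "automorphic" will mean attached to a regular algebraic, conjugate self-dual, cuspidal representation of $\mathrm{GL}_n$.

**Theorem B.** *Assume PD$(n,p)$. Let $F$ be an imaginary CM field with $\zeta_p\notin F$. Let $r:G_F\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ be continuous and almost everywhere unramified, with $r^c\cong r^\vee\varepsilon^{1-n}$. Suppose that*

1. *$r$ is de Rham with distinct Hodge–Tate weights at all places above $p$;*
2. *$\bar r$ is automorphic and $\bar r(G_{F(\zeta_p)})$ is adequate in the sense of [Th].*

*Then $r$ is automorphic.*

**Corollary C.** *Let $F$ be totally real. Let $\rho:G_F\to \mathrm{GL}_2(\overline{\mathbb Q}_p)$ be continuous, almost everywhere unramified, and de Rham with distinct Hodge–Tate weights above $p$. If $\bar\rho$ is modular and $\bar\rho(G_{F(\zeta_p)})$ is adequate, then $\rho$ comes from a Hilbert modular form.*

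For $p\ge7$, adequacy here just means that $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible.

For $n=2$, the $\mu_\sigma(\bar\rho)$ must be the multiplicities of [GK], which are determined by the potentially Barsotti–Tate types. By [GLS] they are nonzero exactly on $W(\bar\rho)$, once normalizations are matched. So $\bar\rho$ has a lift of type $t$ if and only if $\overline{\sigma(t)}$ has a constituent in $W(\bar\rho)$.

We prove nothing for $p=2$, and we do not prove PD$(n,p)$ for $n\ge4$.

### Earlier work

For $\mathrm{GL}_2(\mathbb Q_p)$ the conjecture was proved by Kisin, Paškūnas, Hu–Tan and Tung [Ki2, Pa, HT, Tu], using the $p$-adic local Langlands correspondence. This gives results like Corollary C when $p$ splits completely in $F$.

For arbitrary $K$ and $\tau$, the conjecture was known in minimal weight [GK, BLL]. Other results require small weights [Ba], or generic tame types and $p$ large relative to the weight [LLLM, FL]. Further special cases appear in [X1, X2].

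In unbounded weight, Matsumoto [Ma] treats $\mathrm{GL}_2(\mathbb Q_{p^2})$ under a condition on the Serre weights. Jiang [Ji] proves modularity in parallel weight under additional hypotheses. Emerton–Gee–Pan–Zhu [EGPZ] construct two-dimensional global lifts on arbitrary local components, without proving them automorphic.

Theorems A and B place no restriction on $K$, the local residual representation, the regular weight or the inertial type.

### Method

Breuil, Hellmann and Schraen [BHS1] showed that the patched eigenvariety is a union of components of the local trianguline variety, and related automorphy lifting to the question of which components occur.

On an automorphic eigenvariety, one can look for points of minimal weight by moving towards the boundary of weight space [LWX, JN, NT]. This uses the Fredholm series of a compact operator. No such operator is available on a component not yet known to be automorphic.

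We construct the Fredholm series on the Galois side, for every component (§§2–3). If some components were not automorphic, we could then choose on them a point of minimal weight and almost minimal slope. Either that point is potentially crystalline, hence automorphic, or it has a companion point of smaller slope, which is automorphic and forces the original point to be so. Sections 2–4 are local and unconditional for all $n$.

### Trianguline representations

Let $d=[K:\mathbb Q_p]$. Let $\mathcal T$ and $\mathcal W$ be the rigid spaces of characters of $K^\times$ and $\mathcal O_K^\times$, of dimensions $d+1$ and $d$. Let $\mathbb U$ be the open unit disc. Points of rigid spaces are classical points. Write $z^{\mathbf a}=\prod_\kappa\kappa(z)^{a_\kappa}$.

We use the following results from [KPX]. The cohomology of an affinoid family of $(\varphi,\Gamma)$-modules over the Robba ring is a perfect complex in degrees $[0,2]$, compatible with base change, of Euler characteristic $-d\cdot\text{rank}$. In rank one, $H^0(\mathcal R(\delta))\ne0$ exactly when $\delta=z^{-\mathbf a}$, and $H^2(\mathcal R(\delta))\neq0$ exactly when $\delta=\varepsilon z^{\mathbf a}$, with $\mathbf a\ge0$. These groups are then one-dimensional.

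Call $\delta\in\mathcal T^n$ *regular* if no $\delta_i/\delta_j$ with $i\neq j$ has one of these two forms. Let $\mathfrak X_{\bar\rho}$ be the generic fibre of the framed deformation ring $R_{\bar\rho}$. Let $X^\circ(\bar\rho)\subset\mathfrak X_{\bar\rho}\times\mathcal T^n$ be the set of $(\rho,\delta)$ such that $\delta$ is regular and is the parameter of a triangulation of $D_{\rm rig}(\rho)$. Its Zariski closure is the *trianguline variety* $X(\bar\rho)$.

A *regular weight* is a tuple of integers $\mathbf k=(k_{\kappa,1}>\dots>k_{\kappa,n})_\kappa$. A tuple $\chi=(\chi_i)$ of smooth characters of $K^\times$ is *separated* if the $\chi_i|_{\mathcal O_K^\times}$ are pairwise distinct. Write $z^{\mathbf k}\chi=(z^{\mathbf k_i}\chi_i)_i$. We need five known facts.

* **(T1)** $X(\bar\rho)$ is equidimensional of dimension $n^2+dn(n+1)/2$, and $X^\circ(\bar\rho)$ is Zariski open and dense in it [BHS1, Théorème 2.6].
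* **(T2)** If $(\rho,\delta)\in X(\bar\rho)$, the Sen weights of $\rho$ are those of the $\delta_i$, and $\rho$ has a triangulation with parameter $(\delta_iz^{\mathbf a_i})_i$ for some integer tuples $\mathbf a_i$ [BHS1, Proposition 2.9; KPX, Theorem 6.3.13].
* **(T3)** If $(\rho,\delta)\in X(\bar\rho)$, then $\mathrm{Hom}(\mathcal R(\delta_1\cdots\delta_i),\wedge^iD_{\rm rig}(\rho))\ne0$ for all $i$. This follows from semicontinuity of $H^0$.
* **(T4)** $X(\bar\rho)$ is normal at $(\rho,z^{\mathbf k}\chi)$ if $\mathbf k$ is a regular weight and $\chi$ is separated [BHS3, Corollary 3.7.10]. Here $\rho$ need not be de Rham.
* **(T5)** Let $\mathbf k$ be a regular weight and $\chi$ smooth. Then $\rho$ has a triangulation with parameter $z^{\mathbf k}\chi$ if and only if it is de Rham of weight $\mathbf k$ and its Weil–Deligne representation has a stable flag, with graded pieces $\chi_i$, in general position with respect to the Hodge filtrations. This is Berger's dictionary [Be2]; compare [BC, §§2.3–2.4].

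## 2. A uniform bound modulo $p$

### 2.1. Bounded lattices

In this section $\pi$ is the cyclotomic variable and $\Gamma=\mathrm{Gal}(K(\mu_{p^\infty})/K)\subset\mathbb Z_p^\times$. Put $\gamma_m=(1+p)^{p^{m-1}}$, always taking $m$ large enough that $\gamma_m\in\Gamma$.

For a finite $\mathbb F_p[G_K]$-module $W$, let $\mathbf D(W)\subset W\otimes\mathbb C_p^\flat$ be its étale $(\varphi,\Gamma)$-module, regarded as a vector space over $\mathbb F_p((\pi))$. Put
$$\mathbf D^+(W)=\mathbf D(W)\cap (W\otimes\mathcal O_{\mathbb C_p^\flat}).$$
This is the largest $\varphi$-stable $\mathbb F_p[[\pi]]$-lattice, and $\mathbf D^+$ is left exact. Call a lattice $\mathfrak M$ *$h$-bounded* if
$$\pi^h\mathfrak M\subset\varphi^*\mathfrak M\subset\mathfrak M,\qquad(\gamma_h-1)\mathfrak M\subset\pi\mathfrak M,$$
where $\varphi^*\mathfrak M$ is the span of $\varphi(\mathfrak M)$. Call $W$ $h$-bounded if $\mathbf D(W)$ has such a lattice. Taking sums, intersections and images shows that this property passes to direct sums, submodules and quotients.

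**Lemma 2.1.** *If $\mathfrak M\subset\mathbf D(W)$ is $h$-bounded, then $\pi^h\mathbf D^+(W)\subset\mathfrak M$, and $\mathbf D^+(W)$ is $2h$-bounded.*

*Proof.* Let $c$ be minimal with $\pi^c\mathbf D^+\subset\mathfrak M$. The corresponding minimal exponent for $\varphi^*\mathbf D^+$ and $\varphi^*\mathfrak M$ is $pc$. Since $\pi^{c+h}\varphi^*\mathbf D^+\subset\pi^h\mathfrak M\subset\varphi^*\mathfrak M$, we get $pc\le c+h$. Thus $c\le h$ and $\pi^{2h}\mathbf D^+\subset\varphi^*\mathbf D^+$.

Also $(\gamma_h-1)\pi^i\mathfrak M\subset\pi^{i+1}\mathfrak M$ for all $i\in\mathbb Z$. So $\gamma_{2h}-1=(\gamma_h-1)^{p^h}$ maps $\mathbf D^+$ into $\pi^{p^h-h}\mathfrak M\subset\pi\mathbf D^+$. ∎

### 2.2. The boundedness theorem

**Theorem 2.2.** *Let $D_A$ be a $(\varphi,\Gamma)$-module over the Robba ring of $K$ with coefficients in an affinoid algebra $A$. There is an $h$ with the following property. Let $A\to L$ be a point, with $L/E$ finite, and let $V$ be an $L$-representation of $G_K$ with $D_{\rm rig}(V)\cong D_A\otimes_AL$. Then $T/pT$ is $h$-bounded for every stable $\mathcal O_L$-lattice $T\subset V$.*

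The family is not assumed étale, and we have no uniform comparison between a norm on the family and the norm defined by $T$. The next lemma makes such a comparison unnecessary. It is an analogue for difference operators of the Dwork–Robba bounds for $p$-adic differential equations.

**Lemma 2.3.** *Let $(\mathcal F,w)$ be a discretely valued field, $a\in\mathcal F^\times$, and $\theta=w(a)>0$. Let $\gamma$ be an automorphism with $w(\gamma f-f)\ge w(f)+\theta$ for all $f$. Let $M$ be an $\mathcal F$-vector space of dimension at most $N$ with a semilinear action of $\gamma$. Suppose that $M$ is spanned by finitely many $e_i$ with $(\gamma-1)e_i\in a\sum_l\mathcal O_{\mathcal F}e_l$. Then every $\gamma$-invariant valuation $w$ on the vector space $M$ satisfies*
$$w((\gamma-1)^kx)\ge w(x)+(k-N+1)\theta\qquad(x\in M,\ k\ge0).$$

*Proof.* Put $\partial=a^{-1}(\gamma-1)$. Then $\partial(fx)=\gamma(f)\partial x+\partial(f)x$ and $w(\partial f)\ge w(f)$. So if $\partial$ preserves an $\mathcal O_{\mathcal F}$-submodule, it preserves its scalar multiples. It preserves $\sum\mathcal O_{\mathcal F}e_l$.

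Fix $x\neq0$ and put $\Lambda_k=\sum_{i\le k}\mathcal O_{\mathcal F}\,a^{-i}(\gamma-1)^ix$. The Leibniz rule gives $\Lambda_{k+1}=\Lambda_k+\partial\Lambda_k$. Hence $\Lambda=\bigcup\Lambda_k$ lies in a multiple of $\sum\mathcal O_{\mathcal F}e_l$, and is free of rank at most $N$.

The images of the $\Lambda_k$ in $\Lambda/\mathfrak m_{\mathcal F}\Lambda$ obey the same recursion. They are therefore nonzero and increase strictly until they fill the space. By Nakayama's lemma, $\Lambda=\Lambda_{N-1}$. Since $\gamma-1$ does not decrease $w$, we have $w\ge w(x)-(N-1)\theta$ on $\Lambda_{N-1}$. Apply this to $a^{-k}(\gamma-1)^kx$. ∎

*Proof of Theorem 2.2.* For rational $0<s<1$, let $\mathcal R^s$ be the ring of analytic functions over $\mathbb Q_p$ on $0<v_p(\pi)\le s$. It has the Gauss valuation $w_s(\sum a_i\pi^i)=\min(v_p(a_i)+is)$.

Restrict scalars from the Robba ring of $K$ to that of $\mathbb Q_p$. For some $s_1$, the module $D_A$ then comes from a finite projective $\mathcal R_A^{s_1}$-module $D_A^{s_1}$, of rank at most $N$ say, with continuous $\Gamma$-action. Its base changes satisfy $\varphi^*D_A^s=D_A^{s/p}$ for $s\le s_1$.

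*Choice of constants.* Choose generators $e_i$ of $D_A^{s_1}$. Let $A'$ be the affinoid algebra of $\mathrm{Sp}\,A\times\{v_p(\pi)=s_1\}$. By continuity there is an $m$ with
$$(\gamma_m-1)e_i\in p\sum_lA'^\circ e_l\quad\text{for all }i.\tag{1}$$
Choose $j$ so large that $Q=p^{m+j-1}$ satisfies $(p^j-N+1)(p^m-1)\ge Q+1$. Put $\gamma=\gamma_{m+j}$, so that $\gamma=1+pQu$ with $u\equiv1\bmod p$. Choose $s_0\in s_1p^{-\mathbb N}$ with $pQs_0\le1$. These choices depend only on $D_A$.

Now fix $L,V,T$, and let $D^s\subset D_{\rm rig}(V)$ be the fibre of $D_A^s$. Below, $s$ ranges over $s_0p^{-\mathbb N}$.

*Step 1: valuations defined by $T$.* Normalize the valuation $v$ of $\mathbb C_p^\flat$ by $v(\pi\bmod p)=1$. Let $\tilde{\mathcal R}^s$ be the extended Robba ring. It is the completion of the $s$-overconvergent elements of $W(\mathbb C_p^\flat)[1/p]$ for the valuations
$$w_{s'}\Big(\sum p^i[x_i]\Big)=\min_i\,(i+s'v(x_i)),\qquad0<s'\le s.$$
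These valuations are multiplicative and Galois invariant, are concave in $s'$, and extend the Gauss valuations. Frobenius is a bijection $\tilde{\mathcal R}^s\to\tilde{\mathcal R}^{s/p}$ with $w_{s/p}\circ\varphi=w_s$. Moreover $D_{\rm rig}(V)\subset V\otimes_{\mathbb Q_p}\bigcup_s\tilde{\mathcal R}^s$. See [Be1] and [KL2, §§4–5].

In fact $D^s\subset V\otimes\tilde{\mathcal R}^s$. Indeed, generators of $D^s$ lie in some $V\otimes\tilde{\mathcal R}^{s'}$. Their images under $\varphi$ are $\mathcal R_L^{s/p}$-combinations of them, so the generators also lie in $V\otimes\tilde{\mathcal R}^{\min(s,ps')}$. Now iterate.

Let $v_T$ be the valuation on the $L$-space $V$ for which an $\mathcal O_L$-basis of $T$ is orthonormal. Choose a $v_T$-orthogonal $\mathbb Z_p$-basis $t_i$ of $T$; then $0\le v_T(t_i)<1$. Define on $D^s$ the tensor product valuation
$$w_s\Big(\sum t_i\otimes x_i\Big)=\min_i\,(v_T(t_i)+w_s(x_i)).$$
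It is $\Gamma$-invariant, and $w_{s/p}(\varphi x)=w_s(x)$.

We have $w_s(fx)=w_s(f)+w_s(x)$ for $f\in\mathcal R^s$. So $w_s$ extends to $M_s=D^s\otimes_{\mathcal R^s}\mathrm{Frac}\,\mathcal R^s$, a vector space over the field $\mathcal F_s=L\otimes\mathrm{Frac}\,\mathcal R^s$. The tensor product valuation on $\mathcal F_s$ is its discrete Gauss valuation. Hence $w_s(fx)\ge w_s(f)+w_s(x)$ for $f\in\mathcal F_s$, and applying this to $f^{-1}$ gives equality.

*Step 2: a bound for $\gamma-1$.* We have $\gamma_m(\pi)/\pi\in1+(p,\pi^{p^m-1})\mathbb Z_p[[\pi]]$. So $\gamma_m$ and $a=\pi^{p^m-1}$ satisfy the hypothesis of Lemma 2.3 on $\mathcal F_s$.

Specialize (1) to $L$ and apply $\varphi^k$, where $s=s_1/p^k$. This shows that the vectors $\varphi^k(e_i)$ satisfy the hypothesis on $M_s$, since membership in a lattice can be checked after completing $\mathcal F_s$. Now $\gamma-1\equiv(\gamma_m-1)^{p^j}$ modulo $p\mathbb Z[\gamma_m]$, and $(Q+1)s\le1$. The lemma therefore gives
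$$w_s((\gamma-1)x)\ge w_s(x)+(Q+1)s\qquad(x\in D^s).\tag{2}$$

*Step 3: a bound for $\psi$.* This is a variant of Tate's estimate for normalized traces. Write $x\in D^{s/p}$ uniquely as $\sum_{i=0}^{p-1}(1+\pi)^i\varphi(x_i)$ with $x_i\in D^s$, so that $\psi(x)=x_0$. The operator $\nabla=\varphi(\pi)^{-Q}(\gamma-1)$ acts on the coordinate $x_i$ by
$$\nabla_i=\pi^{-Q}\big((1+\pi)^{iQu}-1\big)+\pi^{-Q}(1+\pi)^{iQu}(\gamma-1).$$
We have $(1+\pi)^{iQu}\equiv1+i\pi^Q\bmod(p,\pi^{2Q})$. With (2), this shows that $\nabla_i-i$ increases $w_s$ by at least $s$.

Choose $i$ with $w_s(x_i)$ minimal. Let $P\in\mathbb Z_p[X]$ have degree $p-1$, with $P(i)=1$ and $P(l)=0$ for the other $l\in\{0,\dots,p-1\}$. Then $P(\nabla)x-(1+\pi)^i\varphi(x_i)$ has valuation at least $w_s(x_i)+s$. On the other hand, $\nabla$ decreases $w_{s/p}$ by at most $Qs$. Hence
$$w_s(\psi x)\ge w_s(x_i)=w_{s/p}(P(\nabla)x)\ge w_{s/p}(x)-(p-1)Qs.$$
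Summing a geometric series and using $pQs_0\le1$, we obtain
$$w_{s_0}(\psi^kx)\ge w_{s_0/p^k}(x)-1\qquad(k\ge0,\ x\in D^{s_0/p^k}).\tag{3}$$

*Step 4: reduction modulo $p$.* By [CC], the integral overconvergent module $D^\dagger(T)\subset D_{\rm rig}(V)$ surjects onto $\mathbf D(T/p)$, compatibly with $\varphi$, $\psi$ and $\Gamma$. Let $v(\bar x)$ be the least valuation of the coordinates of $\bar x\in\mathbf D(T/p)$ in the basis $t_i$.

An overconvergent $f\in W(\mathbb C_p^\flat)$ with $\bar f\ne0$ has $w_{s'}(f)=s'v(\bar f)$ for all small $s'$. If $\bar f=0$, then $w_{s'}(f)\geq0$ for all small $s'$. By concavity,
$$s_0v(\bar x)\ge w_{s_0}(x)-1\qquad(x\in D^\dagger(T)\cap D^{s_0}).\tag{4}$$

Put $\mathfrak M=\mathbf D^+(T/p)$, and lift a basis of it to $D^\dagger(T)$. For some $k\ge1$, depending on $T$, these lifts lie in $D^{s}$ and have $w_s\ge0$, where $s=s_0/p^k$. Taking $\mathbb Z_p[[\pi]]$-combinations, every element of $\mathfrak M$ has such a lift.

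Given $\bar x\in\mathfrak M$, lift $\varphi^{k-1}(\bar x)$ in this way and apply $\psi^k$. By (3), we get a lift of $\psi(\bar x)$ with $w_{s_0}\ge-1$. Put $c=\lceil2/s_0\rceil$ and choose $l$ with $p^l>c$. Then (2) and (4) give
$$\psi\mathfrak M\subset\pi^{-c}\mathfrak M,\qquad(\gamma-1)^{p^l}\psi\mathfrak M\subset\pi\mathfrak M.$$
The identity $\bar x=\sum_i(1+\pi)^i\varphi\psi((1+\pi)^{-i}\bar x)$ now gives $\pi^{pc}\mathfrak M\subset\varphi^*\mathfrak M$. Since $\mathfrak M=\psi\varphi\mathfrak M\subset\psi\mathfrak M$, we also get $(\gamma_{m+j+l}-1)\mathfrak M\subset\pi\mathfrak M$. So $h=\max(pc,m+j+l)$ works. ∎

**Corollary 2.4.** *For every affinoid $\Omega\subset\mathcal T^n$ there is an $h$ such that $\rho\bmod p$ is $h$-bounded for all $(\rho,\delta)\in X^\circ(\bar\rho)$ with $\delta\in\Omega$.*

*Proof.* It suffices to find one affinoid family containing all the $D_{\rm rig}(\rho)$. Start with $D_1=\mathcal R(\delta_1)$ over $A_1=\mathcal O(\Omega)$. Given $D_{i-1}$ over $A_{i-1}$, choose generators $c_1,\dots,c_b$ of $H^1(D_{i-1}(\delta_i^{-1}))$. Over $A_i=A_{i-1}\langle t_1,\dots,t_b\rangle$, let $D_i$ be the extension of $\mathcal R(\delta_i)$ by $D_{i-1}$ with class $\sum t_lc_l$.

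Near a point with regular parameter $H^2$ vanishes, so $H^1$ commutes with specialization to that point. Every extension class there is thus a specialization of $\sum t_lc_l$, up to a nonzero scalar. So $D_n$ is the required family. ∎

### 2.3. The dimension of the bounded locus

Put $R=R_{\bar\rho}$ and $\nu=n^2+dn(n-1)/2$. Let $J_h$ be the intersection of the open ideals $\mathfrak b\ni\varpi$ for which the Galois module $(R/\mathfrak b)^n$ is $h$-bounded. This set of ideals is closed under finite intersection and enlargement. By Chevalley's lemma, it consists of all open ideals containing $J_h$.

**Proposition 2.5.** *There are $y_1,\dots,y_\nu\in\mathfrak m_R$ such that, for every $h$, the ideal $J_h+(y_1,\dots,y_\nu)$ contains a power of $\mathfrak m_R$.*

*Proof.* The reduced Emerton–Gee stack $\mathcal X_{n,\rm red}$ is algebraic and equidimensional of dimension $dn(n-1)/2$. Its pullback along the versal map $\mathrm{Spf}\,R\to\mathcal X_n$ is $\mathrm{Spf}\,R/I$, with $\dim R/I=\nu$ [EG2, Theorem 6.5.1, §§3.6, 8.3]. Let the $y_i$ lift a system of parameters of $R/I$.

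If the assertion fails, there is a finite local homomorphism $\xi:R\to\mathbb F'[[t]]$, with $\mathbb F'/\mathbb F$ finite, which kills $J_h$ and the $y_i$. We show that $\xi$ kills $I$, which is a contradiction.

The Galois modules $W_m=(\mathbb F'[t]/t^m)^n$ defined by $\xi$ are $h$-bounded. By Lemma 2.1, the images of $\mathbf D^+(W_{m'})$ in $\mathbf D(W_m)$, for $m'\ge m$, are $2h$-bounded and contain $\pi^{2h}\mathbf D^+(W_m)$. They therefore stabilize at a $2h$-bounded lattice $\mathfrak N_m$.

Put $\mathfrak N=\varprojlim\mathbf D^+(W_m)$. Left exactness of $\mathbf D^+$ shows that $\mathfrak N$ is $t$-torsion free, with $\mathfrak N/t^m=\mathfrak N_m$. It is also $t$-adically complete. Let $\mathbf E_K^+$ be the ring of integers of the cyclotomic field of norms of $K$. The lattice $\mathfrak N_1$ is free of rank $n$ over $\mathbf E_K^+\otimes\mathbb F'$, a product of discrete valuation rings. Hence $\mathfrak N$ is free of rank $n$ over $(\mathbf E_K^+\otimes\mathbb F')[[t]]$.

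In the limit, $\pi^{2h}\mathfrak N\subset\varphi^*\mathfrak N$ and $(\gamma_{2h}-1)\mathfrak N\subset\pi\mathfrak N$. The first inclusion makes $\mathfrak N[1/\pi]$ étale. The second makes the $\Gamma$-action continuous for the $\pi$-adic topology. So $\mathfrak N[1/\pi]$ is an étale $(\varphi,\Gamma)$-module with coefficients in the *discrete* ring $\mathbb F'[[t]]$. (To match the conventions of [EG2], descend along the torsion subgroup of $\Gamma$.)

It defines a morphism $\mathrm{Spec}\,\mathbb F'[[t]]\to\mathcal X_n$, which factors through $\mathcal X_{n,\rm red}$ because its source is reduced. Modulo $t^m$ this morphism classifies $W_m$. Thus $\xi(I)=0$. ∎

## 3. Components of the trianguline variety

Take finitely many fields $K_v$, with uniformizers $\varpi_v$, and representations $\bar\rho_v$. Put $X=\prod X(\bar\rho_v)$ and $X^\circ=\prod X^\circ(\bar\rho_v)$. Terms such as "separated" are applied at each $v$. Define
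$$\alpha_{v,i}=(\delta_{v,1}\cdots\delta_{v,i})(\varpi_v),\qquad\alpha=\prod_{v,i}\alpha_{v,i}.$$
Exterior powers of étale modules are étale, so (T3) gives $|\alpha_{v,i}|\le1$ on $X$.

The functions of Proposition 2.5 and the restrictions of $\delta$ to the units define a map
$$X\to\mathcal B:=\prod_v(\mathbb U^{\nu_v}\times\mathcal W_v^n).$$
By (T1), $\dim X=\dim\mathcal B$.

**Theorem 3.1.** *The map $f:X\to\mathcal B\times\mathbb G_m$, with last coordinate $\alpha$, is finite.*

*Proof.* Let $Y$ be an affinoid open in the target. On $f^{-1}(Y)$ we have $|\alpha|\le|\alpha_{v,i}|\le1$, so $\delta$ stays in an affinoid. By Corollary 2.4 there is an $h$ such that, at each $v$, the elements of $J_h$ are bounded by $|\varpi|$ on $X^\circ\cap f^{-1}(Y)$. The $y_i$ are bounded there by a constant less than $1$.

By Proposition 2.5, there is then a $c<1$ bounding all elements of the maximal ideals of the $R_{\bar\rho_v}$ on this set. The same bound holds on $f^{-1}(Y)$, since by (T1) every nonempty admissible open meets $X^\circ$.

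Now $f^{-1}(Y)$ is a closed analytic subspace of some $Y\times\mathbb U^a\times\mathbb G_m^b$. We have shown that it lies in the product of $Y$ with closed discs and annuli, which are relatively compact in larger ones. So it is affinoid and proper over $Y$, hence finite by Kiehl's theorem. ∎

**Proposition 3.2.** *Let $Z$ be an irreducible component of $X$, let $\mathbf k$ be a regular weight, and let $0<\mu<\sup_Z|\alpha|$. Then $Z$ contains a point $x=(\rho,z^{\mathbf k}\chi)$ with $\chi$ separated and $|\alpha(x)|>\mu$.*

*Proof.* Write each $\mathcal O_{K_v}^\times$ as the product of a finite group and a free $\mathbb Z_p$-module. The component $\mathcal B^0$ of $\mathcal B$ under $Z$ is an open unit polydisc. We can choose coordinates $t_1,\dots,t_b$ on it so that, whenever all $1+t_i$ are $p$-power roots of unity, the weight is $z^{\mathbf k}$ times a character of finite order. Call these the torsion points.

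By Theorem 3.1, $f(Z)$ is a hypersurface in $\mathcal B^0\times\mathbb G_m$. In the coordinate $T=\alpha^{-1}$ it lies in $|T|\ge1$, so it is closed in $\mathcal B^0\times\mathbb A^1$. We claim that it is the zero set of an entire series
$$P=1+\sum_{j\ge1}a_jT^j,\qquad a_j\in\mathcal O[[t_1,\dots,t_b]].$$
(Compare the theory of Fredholm hypersurfaces in [CM].)

Let $\mathcal B'\subset\mathcal B^0$ be a closed polydisc, and extend scalars so that its radius is in the value group. Tate algebras are factorial, so the reduced hypersurface has an equation $P_l$ on $\mathcal B'\times\{|T|\le p^l\}$. Normalize it to equal $1$ at $T=0$. The unit $P_{l+1}/P_l$ is then within $p^{l_0-l}$ of $1$ on $|T|\le p^{l_0}$, for $l>l_0$. So the $P_l$ converge to an entire equation with constant term $1$. This equation is unique, because an entire function without zeros is constant. The equations for varying $\mathcal B'$ therefore descend to $E$ and glue. As $P$ has no zeros in $|T|<1$, we have $|a_j|\le1$ everywhere. This proves the claim.

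By Newton polygons, the largest value of $|\alpha|$ on the fibre of $Z$ over $\beta\in\mathcal B^0$ is $\sup_j|a_j(\beta)|^{1/j}$, interpreted as $0$ for an empty fibre. So some $a_j$ has Gauss norm $\|a_j\|>\mu^j$.

For any $a\in\mathcal O[[t_1,\dots,t_b]]$, the supremum of $|a|$ on torsion points is $\|a\|$. In one variable this follows from Weierstrass preparation, since $|\zeta-1|\to1$ as the order of $\zeta$ grows. In general, expand in $t_b$, apply induction to a coefficient of maximal norm, and then use the one-variable case.

At torsion points, separatedness is implied by the nonvanishing of the nonzero power series
$$g=\prod_{v,\ i\ne i'}\Big(\big(\delta_{v,i}\delta_{v,i'}^{-1}z^{\mathbf k_{v,i'}-\mathbf k_{v,i}}\big)(1+p)-1\Big).$$
Apply the previous paragraph to $a_jg$. Since the Gauss norm is multiplicative, we find a torsion point $\beta$ with $g(\beta)\ne0$ and $|a_j(\beta)|>\mu^j$. The fibre over $\beta$ contains the required point. ∎

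**Theorem 3.3.** *Fix a regular weight $\mathbf k$. Let $\mathcal A$ be a union of irreducible components of $X$. Suppose that for all separated $\chi$:*

* *(a) if $(\rho,z^{\mathbf k'}\chi)\in\mathcal A$, where $\mathbf k'$ is a permutation of $\mathbf k$ at each embedding, then $(\rho,z^{\mathbf k}\chi)\in\mathcal A$;*
* *(b) every point of $X^\circ$ with parameter $z^{\mathbf k}\chi$ lies in $\mathcal A$.*

*Then $\mathcal A=X$.*

*Proof.* Suppose not. Let $\mu\in(0,1]$ be the supremum of $|\alpha|$ on the components not contained in $\mathcal A$, and put $c=\max_v|\varpi_v|<1$. By Proposition 3.2, one of these components contains a point $x=(\rho,z^{\mathbf k}\chi)$ with $\chi$ separated and $|\alpha(x)|>c\mu$. By (T4), $x$ lies on only one component, so $x\notin\mathcal A$.

By (T2), there is a point $x'=(\rho,z^{\mathbf k'}\chi)\in X^\circ$, with $\mathbf k'$ a permutation of $\mathbf k$ at each embedding. By (b), $\mathbf k'\ne\mathbf k$. Every initial partial sum of $\mathbf k'$ is at most the corresponding sum for $\mathbf k$, and at least one is smaller. Therefore
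$$|\alpha(x')|\ge c^{-1}|\alpha(x)|>\mu.$$
So $x'\in\mathcal A$, and (a) gives $x\in\mathcal A$, a contradiction. ∎

## 4. Semistable points

Return to a single field $K$, and fix a regular weight $\mathbf k$. Call a lift $\rho$ of $\bar\rho$ *good* if it has a triangulation with parameter $\delta=z^{\mathbf k}\chi$, where the $\chi_i$ are unramified and
$$\prod_{j\in J}\chi_j\ne\chi_1\cdots\chi_i\quad\text{whenever }|J|=i,\ J\ne\{1,\dots,i\}.\tag{5}$$
In particular the $\chi_i$ are distinct.

**Lemma 4.1.** *Good lifts are Zariski dense in the semistable deformation ring of weight $\mathbf k$.*

*Proof.* After inverting $p$, the map from this deformation space to the stack of filtered $(\varphi,N)$-modules is formally smooth at closed points [Ki1, §3.3]. By (T5), it suffices to show that the constructible locus with a stable flag in general position satisfying (5) is dense in that stack.

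A $(\varphi,N)$-module amounts to a pair of matrices with $\Phi$ invertible and $N\Phi=q\Phi N$, where $q$ is the residue cardinality. For fixed $N$, the possible $\Phi$ form a coset of the connected centralizer of $N$. A general such $\Phi$ has strings of eigenvalues $a_j,qa_j,\dots,q^{n_j-1}a_j$, where the $n_j$ are the Jordan block sizes and the $a_j$ are general. Listing the strings one after another gives a stable flag satisfying (5). General Hodge filtrations are in general position with respect to it. ∎

**Lemma 4.2.** *Let $\rho$ be good, with parameter $\delta=z^{\mathbf k}\chi$.*

1. *$(\rho,\delta)\in X(\bar\rho)$.*
2. *If $\mathbf k'$ is obtained by exchanging $k_{\kappa,i}$ and $k_{\kappa,i+1}$ for one $\kappa$ and $i$, then $(\rho,z^{\mathbf k'}\chi)\notin X(\bar\rho)$.*

*Proof.* (1) The issue is that $\delta$ may not be regular. Call $(i,j)$ *special* for a parameter $\delta'$ if $H^2(\mathcal R(\delta'_i/\delta'_j))\ne0$. On a small affinoid neighbourhood $\Omega$ of $\delta$, all $H^0(\mathcal R(\delta_i'/\delta_j'))$ with $i\neq j$ vanish. Moreover $(i,j)$ is special for $\delta'\in\Omega$ only if it is special for $\delta$ and $\delta'_i/\delta'_j=\delta_i/\delta_j$.

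A special pair for $\delta$ has $\chi_i/\chi_j=|\cdot|_K$. Since the $\chi_i$ are distinct, these pairs form disjoint chains. So the locus in $\Omega$ with exactly $l$ special pairs has codimension at least $l(d+1)$.

We build pointed affinoids $Y_n\to\dots\to Y_1=\Omega$ carrying triangulated families $D_j$ that deform the steps of the given triangulation. Start with $D_1=\mathcal R(\delta'_1)$. Near the base point of $Y_{j-1}$, the cohomology of $D_{j-1}(\delta_j'^{-1})$ is computed by a complex of free modules in degrees $1$ and $2$, of ranks $a$ and $b$ with $a-b=d(j-1)$. Its kernel is cut out by $b$ equations in $Y_{j-1}\times\mathbb A^a$ and carries a universal extension $D_j$. Let $Y_j$ be a neighbourhood of the given extension class.

Every component of $Y_n$ has dimension at least $\dim\Omega+dn(n-1)/2$. The fibre over a parameter with $l$ special pairs has dimension at most
$$\sum_{i<j}\dim H^1(\mathcal R(\delta_i'/\delta_j'))\le dn(n-1)/2+l.$$
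So the points with regular parameter are Zariski dense in $Y_n$.

By [KL1, Theorem 0.2], near the base point $D_n$ comes from a family of Galois representations. After choosing a basis and shrinking, this is a family of lifts of $\bar\rho$ through $\rho$. The resulting map to $\mathfrak X_{\bar\rho}\times\mathcal T^n$ sends a Zariski dense set into $X^\circ(\bar\rho)$. It therefore sends the base point into $X(\bar\rho)$.

(2) Otherwise (T3) gives a nonzero map from $\mathcal R(\delta_1\cdots\delta_i\,\kappa^{-m})$, where $m=k_{\kappa,i}-k_{\kappa,i+1}>0$, to some graded piece $\mathcal R(\prod_{j\in J}\delta_j)$ of $\wedge^iD_{\rm rig}(\rho)$. The ratio of the two characters must be algebraic, so $J=\{1,\dots,i\}$ by (5). But $H^0(\mathcal R(\kappa^m))=0$. ∎

## 5. Automorphy lifting

From now on assume PD$(n,p)$.

### 5.1. The patched module

Let $F$ and $\bar r$ satisfy the hypotheses of Theorem B. Assume in addition that:

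* $F^+\neq\mathbb Q$, and $F/F^+$ is unramified at all finite places;
* $G/F^+$ is a unitary group in $n$ variables for $F/F^+$, compact at infinity and quasi-split at all finite places;
* $\bar r$ has an automorphic lift unramified outside a finite set $S$ of split places, which contains the set $S_p$ of places above $p$.

Choose a place of $F$ above each $v\in S$, and let $\bar\rho_v$ be the corresponding restriction of $\bar r$. Put $G_p=\prod_{v\mid p}\mathrm{GL}_n(F_v^+)$, with standard maximal compact subgroup $K_p$ and Iwahori subgroup $\mathrm{Iw}$.

Fix a sufficiently small tame level $U^p$, hyperspecial outside $S$. At $v\in S\setminus S_p$, take $U_v$ so small that every irreducible generic representation whose parameter lifts $\bar\rho_v$ has $U_v$-fixed vectors. This is possible because the conductors of such lifts are bounded.

Let $\widehat S$ be the space of $p$-adic automorphic forms on $G$ of level $U^p$, localized at $\bar r$. Let $R_S$ be the ring of conjugate self-dual deformations of $\bar r$ unramified outside $S$. We use base change, descent and multiplicity one for $G$ [La], and local–global compatibility [Ca].

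Patching [CEG+; BHS1, Théorème 3.5] provides the following objects.

* A ring $R_\infty=(\widehat\bigotimes_{v\in S}R_v)[[x_1,\dots,x_g]]$, where $R_v$ is the maximal reduced $\mathcal O$-flat quotient of $R_{\bar\rho_v}$.
* A power series ring $S_\infty$ over $\mathcal O$, with augmentation ideal $\mathfrak a$, a map $S_\infty\to R_\infty$, and a surjection $R_\infty/\mathfrak a\to R_S$. Its dimension is $1+g+n^2|S|+[F^+:\mathbb Q]n(n-1)/2$.
* An $R_\infty[G_p]$-module $M_\infty$, finite projective over $S_\infty[[K_p]]$, whose dual Banach representation $\Pi$ satisfies $\Pi[\mathfrak a]=\widehat S$.

For a continuous representation $\sigma^\circ$ of $K_p$ on a finite $\mathcal O$-module, put $M_\infty(\sigma^\circ)=M_\infty\otimes_{\mathcal O[[K_p]]}\sigma^\circ$. This is exact in $\sigma^\circ$ and finite over $S_\infty$. If $\sigma^\circ$ is a lattice in $\sigma$, it is free over $S_\infty$, and its fibre at a characteristic zero point $y$ is dual to $\mathrm{Hom}_{K_p}(\sigma,\Pi[\mathfrak m_y])$.

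Write the generic fibre of $R_\infty$ as $\mathfrak X^p\times\prod_{v\mid p}\mathfrak X_{\bar\rho_v}$, with the variables $x_i$ included in $\mathfrak X^p$. Put $\iota(\delta)=\delta_B\cdot(\delta_{v,i}\varepsilon^{i-1})_{v,i}$, where $\delta_B$ is the modulus character. The *patched eigenvariety* $X_p$ consists of the $(y,\delta)$ such that $\iota(\delta)$ occurs in Emerton's Jacquet module $J_B(\Pi[\mathfrak m_y]^{\rm an})$. With $X$ as in §3, it has these properties.

* **(P1)** $X_p$ is a union of irreducible components of $\mathfrak X^p\times X$ [BHS1, Théorème 3.21].
* **(P2)** Let $\mathbf k$ be a regular weight, $\mathbf k'$ a permutation of it at each embedding, and $\chi$ smooth. If $(y,z^{\mathbf k'}\chi)\in X_p$, then $(y,z^{\mathbf k}\chi)\in X_p$. This is the strong linkage theorem [BHS2, Theorem 5.5].

### 5.2. All components are automorphic

**Theorem 5.1.** $X_p=\mathfrak X^p\times X$.

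*Proof.* We first show that $\bar r$ has a potentially diagonalizable automorphic lift. As a representation of the pro-$p$ Iwahori subgroup, $\widehat S$ is a nonzero sum of copies of the space of continuous functions. It therefore contains an affine generic character. This gives an automorphic lift of weight zero which is supercuspidal above $p$ [GR]. That lift is potentially crystalline, and PD$(n,p)$ applies to it.

We may thus use [BLGG, Theorem A.4.1], the version for adequate image of [BLGGT, Theorem 4.4.1]. It says the following. Given lifts of $\bar\rho_v$ for $v\in S$, potentially diagonalizable of regular weight for $v\mid p$, there is an automorphic lift of $\bar r$, unramified outside $S$, lying on a common irreducible component with each given lift. For $v\mid p$, this refers to components of potentially crystalline deformation rings.

Enlarge $E$ so that the components of $\mathfrak X^p$ are geometrically irreducible. Fix one, $\mathfrak Y$, and an $E$-point $\eta\in\mathfrak Y$ lying on no other. By (P1), the set
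$$\mathcal A=\{x\in X:(\eta,x)\in X_p\}$$
is the union of the components $Z$ of $X$ with $\mathfrak Y\times Z\subset X_p$. We apply Theorem 3.3, with $\mathbf k=(0,-1,\dots,1-n)$ at every embedding. Condition (a) is (P2).

For (b), let $x=(\rho,z^{\mathbf k}\chi)\in X^\circ$ with $\chi$ separated. By (T5), each $\rho_v$ is de Rham. Its monodromy operator vanishes because its inertial characters are distinct. So $\rho_v$ is potentially diagonalizable, by PD$(n,p)$.

Let $\mathcal C$ be the geometrically irreducible component through $\rho$ of the product of the potentially crystalline deformation spaces, which are smooth [Ki1]. Over $\mathcal C$, the Weil representation is a sum of characters, ordered by their restrictions to inertia. This gives an analytic map
$$s:\rho'\mapsto(\rho',z^{\mathbf k}\chi(\rho')),\qquad s(\rho)=x.$$
General position of the associated flags is a Zariski open condition, and it holds at $\rho$. So $s(\mathcal C)\subset X$, by (T5).

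The theorem quoted above gives an automorphic lift defining a point $(\eta',\rho')\in\mathfrak Y\times\mathcal C$. Its local components are generic, so $\eta'$ lies on no other component of $\mathfrak X^p$ [BLGGT, Lemma 1.3.2]. By our choice of level, this lift contributes to $\widehat S$. Above $p$ it is an irreducible principal series, whose Jacquet module contains all orderings of the inducing characters. Hence $(\eta',s(\rho'))\in X_p$, and so $s(\rho')\in\mathcal A$.

By (T4), only one component of $X$ passes through $s(\rho')$. Since $\mathcal C$ is irreducible, that component contains $s(\mathcal C)$, and in particular $x$. This proves (b), so $\mathcal A=X$. ∎

**Theorem 5.2.** *Let $\lambda$ be dominant and $k_{\kappa,i}=\lambda_{\kappa,i}+1-i$. Let $\sigma_\lambda^\circ$ be a lattice in $V_\lambda\otimes\mathrm{Ind}_{\rm Iw}^{K_p}1$. The support of $M_\infty(\sigma_\lambda^\circ)$ contains every point $y$ whose components above $p$ are semistable of weight $\mathbf k$.*

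*Proof.* The support is closed. By Lemma 4.1 we may assume that these components are good, with parameter $\delta=z^{\mathbf k}\chi$. By Lemma 4.2(1) and Theorem 5.1, there is a nonzero $\iota(\delta)$-eigenvector $\phi\in J_B(\Pi[\mathfrak m_y]^{\rm an})$. Viewed in $\Pi[\mathfrak m_y]^{\rm an}$, it is a highest weight vector of weight $\lambda$.

We use the standard argument for classicality at non-critical points. Let $Y$ be the lowering operator for the simple root $(\kappa,i)$, and put $m=k_{\kappa,i}-k_{\kappa,i+1}$. If $Y^m\phi\ne0$, it is an eigenvector in the Jacquet module with character $\iota(z^{\mathbf k'}\chi)$, where $\mathbf k'$ is as in Lemma 4.2(2) [Em, Proposition 4.4.4]. That lemma and (P1) exclude this.

So all these vectors vanish, and $\phi$ generates the finite-dimensional module $V_\lambda$ under the Lie algebra. It thus lies in a locally algebraic subrepresentation $V_\lambda\otimes\pi_p$ of $\Pi[\mathfrak m_y]$, with $\pi_p$ smooth and admissible. Since $\chi$ is unramified, the Jacquet module of $\pi_p$ contains an unramified character [Em, §4.3]. By the Borel–Casselman theorem, $\pi_p^{\rm Iw}\ne0$. So the fibre of $M_\infty(\sigma_\lambda^\circ)$ at $y$ is nonzero. ∎

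*Proof of Theorem B.* Make a solvable CM base change, linearly disjoint from $\overline F^{\ker\bar r}(\zeta_p)$, as in [CHT, §4.4]. We can arrange that the assumptions of §5.1 hold, that $r$ is unramified outside $S$, and that $r$ is semistable above $p$.

Then $r$ defines a point of $R_S$, hence a point $y$ of $R_\infty/\mathfrak a$. By Theorem 5.2, $\widehat S[\mathfrak m_y]=\Pi[\mathfrak m_y]$ has nonzero locally algebraic vectors. These are classical automorphic forms, so $r$ is automorphic. Solvable descent [BLGGT, Lemma 2.2.2] finishes the proof. ∎

*Proof of Corollary C.* Let $\rho_0$ be a modular lift of $\bar\rho$ of regular weight. Choose a quadratic CM extension $F'/F$, linearly disjoint from $\overline F^{\ker\bar\rho}(\zeta_p)$, and split above $p$ and at the places where $\rho$ or $\rho_0$ ramifies. By [CHT, §4.1] and [BLGGT, Lemma A.2.5], we may twist $\rho|_{G_{F'}}$ and $\rho_0|_{G_{F'}}$ by congruent de Rham characters so that both satisfy $r^c\cong r^\vee\varepsilon^{-1}$. Apply Theorem B, untwist, and descend [BLGGT, §2.2]. ∎

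## 6. Proof of Theorem A

We follow the passage from automorphy lifting to multiplicities in [Ki2, GK, EG1].

By [EG2, Theorem 6.4.4], $\bar\rho$ has a potentially diagonalizable lift of regular weight. Since $p\nmid2n$, [EG1, Corollary A.7] then gives $F$, $G$ and $\bar r$ as in §5.1, with $F_v^+\cong K$ and $\bar\rho_v\cong\bar\rho$ for all $v\mid p$. We may take $S=S_p\cup\{v_1\}$, where all lifts of $\bar\rho_{v_1}$ are unramified and $R_{v_1}$ is formally smooth [CEG+, §§2.1, 2.3]. Let $c>0$ be the dimension of the $U_{v_1}$-invariants of an unramified principal series. It does not depend on the inducing character.

Choose types $t_v=(\lambda_v,\tau_v,*_v)$ for $v\mid p$. Let $R_\infty(\mathbf t)$ be the corresponding quotient of $R_\infty$, a power series ring over $\widehat\bigotimes_vR_{\bar\rho}^{t_v}$. If nonzero, it is reduced and equidimensional of dimension $\dim S_\infty$.

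Put $M=M_\infty(\bigotimes_v\sigma(t_v)^\circ)$. The action of $R_\infty$ on $M$ factors through $R_\infty(\mathbf t)$, by local–global compatibility at the finite levels of the patching construction. (See the proof of [CEG+, Lemma 4.18], which applies equally to $\sigma^{\rm ss}$.) Being free over $S_\infty$, the module $M$ is zero or maximal Cohen–Macaulay over $R_\infty(\mathbf t)$.

**Claim.** *$M$ has generic rank $c$ on every component of $R_\infty(\mathbf t)$.*

After enlarging $E$, a component is given by components $\mathcal C_v$ of the rings $R_{\bar\rho}^{t_v}$. Let $R_{\mathcal C}$ be the quotient of $R_S$ with these local conditions. We find a characteristic zero point of it by the method of Khare and Wintenberger. By [BLGGT, Proposition 1.5.1], $\dim R_{\mathcal C}\ge1$. It therefore suffices to show that $R_{\mathcal C}$ is finite over $\mathcal O$.

Choose a solvable CM extension $F'/F$ which preserves the assumptions of §5.1 and trivializes the $\tau_v$. Let primes denote the objects attached to $F'$. By Theorem 5.2, the support of the finite $S'_\infty$-module $M'_\infty(\sigma_\lambda^\circ)$ contains the spectrum of the semistable quotient of $R'_\infty$ of weight $\lambda$. That quotient is therefore Artinian modulo $(\varpi,\mathfrak a')$. Hence the global semistable deformation ring of weight $\lambda$ over $F'$ is finite over $\mathcal O$. By [BLGGT, Lemma 1.2.3], $R_{\mathcal C}$ is finite over this ring, as required.

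So $R_{\mathcal C}$ has a characteristic zero point, and it is automorphic by Theorem B. Let $y$ be the corresponding point on the chosen component. The local components of the automorphic representation are generic, so $R_\infty(\mathbf t)$ is regular at $y$ [Al, Theorem 1.2.7]. Thus $M$ is locally free at $y$, of rank
$$\dim\mathrm{Hom}_{K_p}\Big(\bigotimes_v\sigma(t_v),\widehat S[\mathfrak m_y]\Big).$$
This equals $c$, by multiplicity one for $G$ and for the $\sigma^{*_v}(\tau_v)$. The claim follows.

Take multiplicities in dimension $\dim S_\infty-1$. By the claim and [Ki2, §1.3],
$$e(M/\varpi)=c\prod_{v\mid p}e(R_{\bar\rho}^{t_v}/\varpi).\tag{6}$$
If some $R_{\bar\rho}^{t_v}$ is zero, both sides vanish.

Fix $v_0\mid p$ and a type $t_0$ with $R_{\bar\rho}^{t_0}\ne0$. For a Serre weight $\sigma$, placed at $v_0$, define
$$\mu_\sigma(\bar\rho)=\frac{e\big(M_\infty(\sigma\otimes\bigotimes_{v\ne v_0}\sigma(t_0)^\circ)\big)}{c\cdot e(R_{\bar\rho}^{t_0}/\varpi)^{|S_p|-1}}\in\mathbb Q_{\ge0}.$$
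Exactness of $M_\infty(-)$, additivity of $e$, and (6) give the formula of Theorem A for every $t$. Finally, the reductions of the $V_\lambda$ generate the Grothendieck group of mod $p$ representations of $\mathrm{GL}_n(\mathcal O_K)$ over $\mathbb Z$ [EG1, §4.1]. So the $\mu_\sigma(\bar\rho)$ are integers and are uniquely determined. ∎
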